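\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newenvironment{pf}{\noindent\textit{Proof}: \ignorespaces}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{H_{\mathrm{p}}}
\newcommand{\Hf}{H_{\mathrm{f}}}
\newcommand{\Ht}{\widetilde H}
\newcommand{\rh}{\varrho}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\begin{center}
{\Large\bf Infrared factorization and the sharp decay law\\[1mm] in Nelson's massless model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
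\end{center}

\begin{abstract}
We prove that in three dimensions the transition amplitudes of Nelson's massless model in Fock space factorize, with a relative error which is small uniformly in time. One factor is the amplitude in the infrared regular (Euclidean) representation. The other is explicit and decays like $t^{-\gamma}$, $\gamma=e^2/4\pi^2$. This holds for every coupling, for general external potentials and for all energies below the ionization threshold. The exponent is optimal, and the eigenvalues of the regular Hamiltonian reappear as power singularities of the Fock space resolvent. At arbitrary energies we obtain a power law decay with constants independent of the potential.
\end{abstract}

\section{Introduction}

Nelson's massless model in three dimensions has the Hamiltonian
\begin{align}\label{ham}
H={}&\Big(-\frac12\Delta+V(q)\Big)\otimes1+1\otimes\int_{\R^3}|k|\,a^*(k)a(k)\,dk\\
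&+\int_{\R^3}\frac{\hat\rh(k)}{\sqrt{2|k|}}\Big(e^{ik\cdot q}\otimes a(k)+e^{-ik\cdot q}\otimes a^*(k)\Big)dk\nonumber
\end{align}
on $L^2(\R^3,dq)\otimes{\cal F}_{\rm sym}$. We call the first two terms $\Hp$ and $\Hf$. The potential $V$ is real and locally integrable, its negative part is form bounded relative to $-\Delta/2$ with bound less than one, and $\Hp$ is the form sum. Nothing else is required of $V$. The charge distribution $\rh$ is a real radial Schwartz function, and $\hat\rh(k)=(2\pi)^{-3/2}\int\rh(x)e^{-ik\cdot x}dx$. The total charge $e=\int\rh(x)dx$ is any non-zero number. By the Kato--Rellich theorem $H$ is self-adjoint on $D(\Hp)\cap D(\Hf)$, and $E_0=\inf\Spec H$ is finite. The ionization threshold is
\begin{equation}
\Sigma=\lim_{R\to\infty}\inf\big\{(\psi,H\psi):\ \|\psi\|=1,\ \psi=0\text{ for }|q|<R\big\}.
\end{equation}
It is infinite for confining potentials.

L\H{o}rinczi, Minlos and Spohn \cite{LMS} proved for confining $V$ that $H$ has no ground state. Hence $H$ is not unitarily equivalent with the Hamiltonian $H_{\rm euc}$, which they constructed from the path measure at weak coupling. The absence of a ground state was extended in \cite{DG,Hir,Pan}. Hiroshima and Matte \cite{HM} proved it for all Kato decomposable potentials and without ultraviolet cut-off. On the other hand, shifting the field by its Coulomb tail turns $H$ into an operator $\Ht$ which does have a ground state if the particle is bound \cite{Ar,Sas,Pan,HM}. Up to an additive constant $\Ht$ is unitarily equivalent with $H_{\rm euc}$ in the setting of \cite{LMS}, see \cite{LMS2}. We therefore take $\Ht$ as the Euclidean Hamiltonian in general.

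These theorems are qualitative. They do not say how strong the divergence is, nor how amplitudes computed with $H$ are related to those computed with $\Ht$. Since the work of Bloch and Nordsieck \cite{BN} one expects that soft bosons contribute a universal factor obeying a power law. This is familiar from perturbation theory \cite{YFS} and from the x-ray edge problem \cite{ND}, and for a fixed source it is an explicit computation \cite{Der}. For a confined quantum particle the closest rigorous result is that of Derezi\'nski and G\'erard \cite{DG}. They show that the asymptotic fields of $H$ contain coherent sectors, but obtain no rate of decay. The local decay estimates known to us concern weak coupling \cite{BF,CFFS,DK} or models which are regular in the infrared \cite{GGM}.

Let $\Pi$ be the projection onto the states having no bosons with $|k|<\si$. As $\si\to0$ it tends strongly to $1$. We put
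\begin{equation}
\gamma=\frac{e^2}{4\pi^2}.
\end{equation}
Our main result, Theorem \ref{tfac}, states that for smooth energy cut-offs $\chi$ supported below $\Sigma$,
\begin{equation}\label{main}
\Pi\,\chi(H)e^{-itH}\,\Pi=Z(t)\Big(\Pi\,\chi(\Ht)e^{-it\Ht}\,\Pi+O(\si)\Big)
\end{equation}
in operator norm and \emph{uniformly in $t\in\R$}. The number $Z(t)$ is explicit, does not depend on $V$, and has modulus comparable to $(1+\si|t|)^{-\gamma}$. For fixed $\si$ we also give a formula whose relative error vanishes as $t\to\infty$. For the potentials of \cite{LMS} these results cover all energies and all couplings, and the exponent $\gamma$ is optimal.

Theorem \ref{tuni} does without the threshold. For an initially localized particle it gives a power law decay at every energy, with constants independent of $V$. In particular $H$ has no eigenvalue at all. The exponent is the optimal one, $\gamma$, up to the energy $E_0+0.719\ldots$. At higher energies the exponent we obtain is smaller. We have not been able to decide whether $\gamma$ is valid for all potentials at all energies. We keep the ultraviolet cut-off throughout.

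The proof conjugates the evolution with a Weyl operator and with a \emph{real} exponential of the field, both taken along classical solutions. The first step is the usual coherent dressing \cite{Fro,DG}. The second is in the spirit of the complex shift of McBryan and Spencer \cite{MS}. It produces an absorbing potential for the particle, whose value at $q=0$ accounts for the power law. A real exponential of the field commutes with $q$, so that localization of the particle carries over from the true evolution to the conjugated one.

The paper is organized as follows. Section 2 introduces $\Ht$ and the shifts of the field. In Section 3 we extract $Z(t)$ by an exact identity. Section 4 contains the proof of (\ref{main}). In Section 5 we show that the exponent is sharp and recover the eigenvalues of $\Ht$ from $H$. Section 6 treats arbitrary energies.

\section{The soft modes of the field}

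\subsection{The infrared regular Hamiltonian}
We write $\om(k)=|k|$, $\phi(f)=a^*(f)+a(f)$, $W(f)=\exp(a^*(f)-a(f))$ and
\[
v_q(k)=\frac{\hat\rh(k)}{\sqrt{2|k|}}\,e^{-ik\cdot q},
\]
so that $H=\Hp+\Hf+\phi(v_q)$. The symbol $(f,f')=\int\bar ff'\,dk$ is used whenever the integral converges absolutely. A time subscript denotes free evolution, $f_s=e^{-is\om}f$.

Fix a smooth $\theta:[0,\infty)\to[0,1]$, supported in $[0,1)$ and equal to $1$ on $[0,\tau]$, where $\tau=(3/4)^{1/\gamma}$. For $0<\si\le1/4$ and $0<\kappa\le1$ let
\[
\vartheta=\kappa\,\theta(\om/\si),\qquad g=\vartheta\,v_0/\om .
\]
The case of interest is $\kappa=1$. Other values are needed only in Section 6. Note that $g\notin L^2$. We define
\begin{equation}
D(s,q)=(v_q,g_s),\qquad h(s,q)=D(s,q)-D(s,0),\qquad d(s)=(g,\om g_s).
\end{equation}
We regard $D(s)$ and $h(s)$ as multiplication operators in $q$, and note that $D(-s)=\overline{D(s)}$. The substitution $a(k)\to a(k)-g(k)$ turns $H$ into
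\begin{equation}\label{hren}
\Ht=H-\phi(\om g)+d(0)-2D(0,q),
\end{equation}
which is self-adjoint on $D(H)$. For $\kappa=1$ this is the Hamiltonian of \cite{LMS2}, up to a constant. Finally, the soft factor is
\begin{equation}\label{zt}
Z(t)=\exp\Big(-\int_{\R^3}\vartheta(2-\vartheta)\frac{v_0^2}{\om^2}\,\big(1-e^{-it\om}\big)\,dk\Big).
\end{equation}

We use the abbreviations
\[
\br s=|s|+\frac1\si,\qquad \ell(x)=\frac{\log(2+|x|)}{1+|x|},\qquad\Lambda(x)=\log^2(2+|x|).
\]
Moreover, for $w>0$ we put
\begin{equation}\label{eta}
F(w)=\frac1{2w}\log\Big|\frac{1+w}{1-w}\Big|,\qquad\eta(w)=\min\{1,F(w)\},
\end{equation}
with $F(1)=\infty$. Since $F\ge1$ on $(0,1]$ and $F$ decreases on $(1,\infty)$, we have $F\ge\eta(w)$ on $(0,w]$. Also $\eta(w)=1$ for $w\le w_*$, where $w_*=1.1996\ldots$ solves $w\tanh w=1$.

Constants $C,c>0$ may depend on $\rh$, $\theta$ and the energy cut-offs. They do not depend on times, nor on $\si$ unless we say so. They depend on $V$ only in Sections 4 and 5.

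\begin{lemma}\label{lker}
\begin{enumerate}
\item $\|D(s)\|+\|h(s)\|\le C\si\ell(\si s)$. The integral of the left hand side over any interval of length $r$ is at most $C\min\{\si r,\Lambda(\si r)\}$.
\item $|D(s,0)|+|d(s)|\le C/\br s$, and $|h(s,q)|\le C|q|^2\br s^{-3}$ for $|q|\le\br s/2$.
\item There are $s_0,C_0$, depending on $\si,\kappa,w$, such that for $s\ge s_0$ and $|q|\le ws$,
\[
\Im h(s,q)\le\kappa\gamma\,(1-\eta(w))\,s^{-1}+C_0s^{-2}.
\]
\item Let $\gamma_\kappa=\kappa(2-\kappa)\gamma$. Then $|Z(t)|$ is comparable to $(1+\si|t|)^{-\gamma_\kappa}$. As $t\to\infty$, $Z(t)=z\,(it)^{-\gamma_\kappa}(1+O(t^{-2}))$, where $z>0$ and the error depend on $\si$. Furthermore,
\begin{equation}\label{zratio}
|Z(t+r)/Z(t)-1|\le C(1+|r|)^C/\br t .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{pf}
For $n=\vartheta,\ \vartheta^2$ or $\vartheta(2-\vartheta)$ let
\[
K_n(s)=\gamma\int_0^\infty n(\om)\frac{\hat\rh(\om)^2}{\hat\rh(0)^2}\,e^{-is\om}\,d\om .
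\]
The amplitude is supported in $[0,\si]$, its $j$-th derivative is $O(\si^{-j})$, and its first derivative vanishes at $0$. Integration by parts gives
\begin{equation}\label{kn}
|K_n^{(j)}(s)|\le C_j\br s^{-1-j},\qquad K_n(s)=\frac{\gamma\,n(0)}{is}+O(\si^{-2}|s|^{-3}).
\end{equation}
Since $2\pi\hat\rh(0)^2=\gamma$, integration over the angles yields
\[
D(s,q)=\frac1{2|q|}\int_{s-|q|}^{s+|q|}K_\vartheta(x)\,dx,\qquad d=K_{\vartheta^2},\qquad(\log Z)'=-iK_{\vartheta(2-\vartheta)} .
\]

For $|q|\le\br s/2$ we have $\br x\ge\br s/2$ on the interval of integration. This gives $|D|\le C/\br s$, and (2) follows by Taylor's formula since the linear term cancels. For $|q|\ge\br s/2$ we get $|D|\le C\log(1+\si|q|)/|q|\le C\si\ell(\si s)$. As $\ell$ decreases with $|x|$, (1) follows.

For (3) write $r=|q|$. The function $-\Im K_\vartheta$ is odd and bounded, and equals $\kappa\gamma/x+O(x^{-3})$ for large $x$. Thus
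\[
-\Im D(s,q)=-\frac1{2r}\int_{|s-r|}^{s+r}\Im K_\vartheta(x)\,dx .
\]
If $|s-r|\ge\sqrt s$, this equals $\kappa\gamma F(r/s)/s+O(s^{-2})$. If $|s-r|<\sqrt s$, it is at least $(\frac12\kappa\gamma\log s-C_0)/2r$, which exceeds $\kappa\gamma/s$ for large $s$. Together with $-\Im D(s,0)=\kappa\gamma/s+O(s^{-3})$ this proves (3).

The first two claims in (4) follow by integrating (\ref{kn}). The phase is fixed by Dirichlet's integral, which gives $\Im\log Z(t)\to-\pi\gamma_\kappa/2$. Lastly, $|\log Z(t+r)-\log Z(t)|\le C|\int_t^{t+r}ds/\br s|$. This is bounded both by $C\log(1+|r|)$ and by $C(1+|r|)^2/\br t$, so that (\ref{zratio}) follows from $|e^x-1|\le|x|e^{|x|}$.
\end{pf}

\subsection{Real and imaginary shifts}
Let $A$ be self-adjoint and let $y(s)$ be a norm continuous family of bounded operators. We denote by $U[A,y](s,s')$ the propagator of $i\partial_s\Phi=(A+y(s))\Phi$, given by the Dyson series. With integrals taken over the interval between $s'$ and $s$,
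\begin{equation}\label{dys}
\|U[A,y]\|\le e^{\int\|y\|},\qquad\|U[A,y]-U[A,y']\|\le e^{\int\|y\|+\|y'\|}\int\|y-y'\| .
\end{equation}
Let $\cal D$ be the space of compactly supported functions $f$ such that $\om^{1/2}f$ is bounded. For $b\in\cal D$ let ${\cal E}_b=\bigcap_{\nu\in\R}D(e^{\nu\phi(b)})$.

\begin{lemma}\label{lshift}
Let $b,j,\zeta(0)\in\cal D$, let $\zeta(s)$ solve $i\dot\zeta=\om\zeta+j$, and let $\psi\in{\cal E}_b$. Then $e^{-isH}\psi\in{\cal E}_{b_s}$ and
\begin{equation}\label{shift}
W(\zeta(s))^*e^{-\phi(b_s)}e^{-isH}\psi=U[H-\phi(j),y](s,0)\,W(\zeta(0))^*e^{-\phi(b)}\psi,
\end{equation}
where
\[
y(s,q)=2\Re(\zeta(s),v_q)-\Re(\zeta(s),j)-2i\Im(b_s,v_q).
\]
\end{lemma}
\begin{pf}
The operators $W(\zeta)$ preserve $D(H)$, and on this domain
\begin{align*}
W(\zeta)^*HW(\zeta)&=H+\phi(\om\zeta)+(\zeta,\om\zeta)+2\Re(\zeta,v_q),\\
-iW(\zeta)^*\partial_sW(\zeta)&=-\phi(i\dot\zeta)+\Im(\zeta,\dot\zeta).
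\end{align*}
The sum of these two operators generates $W(\zeta(s))^*e^{-isH}$. Inserting the equation for $\zeta$ we obtain (\ref{shift}) for $b=0$.

We apply this case with $j=0$ and $\zeta(s)=i\mu b_s$, $\mu\in\R$, and find
\begin{equation}\label{mu}
e^{-i\mu\phi(b_s)}e^{-isH}\psi=U[H,2\mu\Im(b_\cdot,v_q)](s,0)\,e^{-i\mu\phi(b)}\psi .
\end{equation}
The right hand side is entire in $\mu$. By the spectral theorem $e^{-isH}\psi\in{\cal E}_{b_s}$, and (\ref{mu}) holds for all complex $\mu$. Take $\mu=-i$. Since $W(\zeta(s))$ commutes with functions of $q$, the case $b=0$ applied to the resulting Dyson series gives (\ref{shift}).
\end{pf}

If $b$ is supported in $|k|<\si$, then $\Ran\Pi\subset{\cal E}_b$, and a computation in the vacuum shows that
\begin{equation}\label{vac}
W(-b)^*e^{-\phi(b)}\Pi=e^{\|b\|^2}\,\Pi .
\end{equation}

\section{Separation of the soft factor}

For an energy cut-off we write $\chi(\lambda)=\int\hat\chi(r)e^{-ir\lambda}dr$. Let $\chi_0$ be a real, compactly supported function in the Gevrey class of order two, that is, $|\chi_0^{(n)}|\le C^{n+1}(n!)^2$. This class contains cut-offs equal to one on any given compact set and supported in any given neighbourhood of it, and \cite{Rod}
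\begin{equation}\label{gev}
|\hat\chi_0(r)|\le Ce^{-c\sqrt{|r|}} .
\end{equation}
In this section constants depend on $\chi_0$ only through (\ref{gev}). We fix an orthogonal projection $\Pi'\le\Pi$ and set $X=\chi_0(H)\Pi'$. For $t\in\R\cup\{\pm\infty\}$ we define
\begin{align}
N_t&=\int_\R\hat\chi_0(r)\,U[H,D(t-\cdot)-D(-\,\cdot)](0,-r)\,\Pi'\,dr,\\
\Phi_t(s)&=U[\Ht,h(\cdot)+h(t-\cdot)](s,0)\,N_t,
\end{align}
where $D(\pm\infty)=h(\pm\infty)=0$. The integral converges in view of (\ref{dys}), (\ref{gev}) and Lemma \ref{lker}(1).

\begin{theorem}\label{tid}
For every $t\in\R$,
\begin{equation}\label{id}
X^*e^{-itH}X=Z(t)\,\Phi_{-t}(-t/2)^*\,\Phi_t(t/2).
\end{equation}
\end{theorem}
\begin{pf}
Let $b=\frac12(g-g_{-t})\in\cal D$. Then
\[
2\|b\|^2=\int g^2(1-\cos t\om)\,dk\le C\log(2+\si|t|),\qquad2(b_s,v_q)=D(-s,q)-D(t-s,q).
\]
By (\ref{vac}), (\ref{mu}) and Lemma \ref{lker}(1), for real $\nu$,
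\[
\|e^{\nu\phi(b_s)}e^{-i(s+r)H}\Pi\|\le\exp\big(\nu^2\|b\|^2+C|\nu|\Lambda(\si(s+r))\big).
\]
We integrate against $\hat\chi_0(r)$ and use $\Lambda(x+x')\le2\Lambda(x)+2\Lambda(x')$. It follows that $\Ran X\subset{\cal E}_b$ and
\begin{equation}\label{mom}
\|e^{-2\phi(b_s)}e^{-isH}X\|\le Ce^{C\Lambda(\si t)},\qquad|s|\le|t| .
\end{equation}
Next we apply Lemma \ref{lshift} between the times $-r$ and $0$, with $j=0$ and $\zeta(s)=-b_s$. The potential is then $y=-2(b_s,v_q)$. With (\ref{vac}) this gives
\begin{equation}\label{nt}
W(-b)^*e^{-\phi(b)}X=e^{\|b\|^2}N_t .
\end{equation}

Now take $j=\om g$ and $\zeta(s)=-g+\frac12(g_s+g_{s-t})$. This curve lies in $\cal D$, solves $i\dot\zeta=\om\zeta+j$, and has $\zeta(0)=-b$, $\zeta(t)=b_t$. The three terms of $y$ are
\begin{align*}
2\Re(\zeta(s),v_q)&=-2D(0,q)+\Re D(s,q)+\Re D(t-s,q),\\
-\Re(\zeta(s),j)&=d(0)-\tfrac12\Re\big(d(s)+d(t-s)\big),\\
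-2i\Im(b_s,v_q)&=i\Im D(s,q)+i\Im D(t-s,q).
\end{align*}
Hence $H-\phi(j)+y(s)=\Ht+h(s)+h(t-s)+\beta(s)$, with the number
\[
\beta(s)=D(s,0)+D(t-s,0)-\tfrac12\Re\big(d(s)+d(t-s)\big).
\]
Lemma \ref{lshift} and (\ref{nt}) therefore yield
\begin{equation}\label{rep}
W(\zeta(s))^*e^{-\phi(b_s)}e^{-isH}X=\exp\Big(\|b\|^2-i\int_0^s\beta\Big)\,\Phi_t(s).
\end{equation}

Replacing $t$ by $-t$ changes $b$ into $-b_t$. Thus (\ref{nt}) also gives $W(b_t)^*e^{\phi(b_t)}X=e^{\|b\|^2}N_{-t}$. We multiply (\ref{rep}) at $s=t$ from the left by the adjoint of this identity and obtain
\[
X^*e^{-itH}X=\exp\Big(2\|b\|^2-i\int_0^t\beta\Big)\,N_{-t}^*\,\Phi_t(t).
\]
The exponent equals
\[
\int\Big(g^2(1-\cos t\om)+ig^2\sin t\om-\frac{2v_0g}{\om}\big(1-e^{-it\om}\big)\Big)dk=\log Z(t).
\]
Finally, $h(-s)=\overline{h(s)}$ implies
\[
U[\Ht,h(\cdot)+h(t-\cdot)](t,t/2)^*=U[\Ht,h(\cdot)+h(-t-\cdot)](-t/2,0),
\]
so that $N_{-t}^*\Phi_t(t)=\Phi_{-t}(-t/2)^*\Phi_t(t/2)$.
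\end{pf}

It remains to estimate $\Phi_t(s)$. We do this for $0\le s\le t/2\le\infty$, with $s$ finite. Since $h(-s)=\overline{h(s)}$, the same arguments apply when both times are negative. The potential $h$ is not integrable in norm, and (\ref{dys}) gives only the following rough bounds.

\begin{lemma}\label{lrough}
For $0\le 2s\le t\le t'\le\infty$ we have $\|N_t-X\|\le C\si$ and
\[
\|\Phi_t(s)\|\le Ce^{C\Lambda(\si s)},\qquad\|\Phi_t(s)-\Phi_{t'}(s)\|\le Ce^{C\Lambda(\si s)}\,\ell(\si t).
\]
\end{lemma}
\begin{pf}
By (\ref{dys}) and Lemma \ref{lker}(1),
\[
\|N_t-X\|\le C\si\int|\hat\chi_0(r)|\,|r|\,e^{C\Lambda(r)}dr\le C\si .
\]
The bound on $\|\Phi_t(s)\|$ follows in the same way. The inequality $\ell(x-x')\le C\ell(x)(1+|x'|)^2$ gives
\[
\int_{-|r|}^{|r|}\|D(t-u)\|\,du\le C(1+|r|)^3\ell(\si t),
\]
and hence $\|N_t-N_{t'}\|\le C\ell(\si t)$. Moreover $\int_0^s\|h(t-u)\|du\le C\si s\,\ell(\si t)$, because $t-u\ge t/2$. The same holds with $h(t'-u)$ in the integral. Now (\ref{dys}) gives the last claim.
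\end{pf}

The next lemma transfers localization from the true evolution to $\Phi_t$. The essential point is its uniformity in $t$.

\begin{lemma}\label{ltail}
Let $0\le2s\le t\le\infty$ and $R\ge\br s^{1/2}$. Suppose that
\begin{equation}\label{hyp}
\|1_{|q|>R}\,e^{-isH}X\|\le C_1e^{-c_1\sqrt R}.
\end{equation}
Then $\|1_{|q|>R}\,\Phi_t(s)\|\le C\exp(-\frac12R^{1/5})$, where $C$ depends also on $C_1$ and $c_1$.
\end{lemma}
\begin{pf}
Note that $\si s\le R^2$. By Lemma \ref{lrough} we may therefore assume that $R$ is large. Then $T=\si^{-1}\exp(R^{1/5})$ exceeds $2s$.

Suppose first that $t\le T$. By Lemma \ref{lker}(2) the inverse of the scalar factor in (\ref{rep}) has modulus at most $(2+\si t)^C$. The operators $W(\zeta(s))$ and $\phi(b_s)$ commute with $1_{|q|>R}$. For $\|\psi\|=1$ and $\psi_s=e^{-isH}X\psi$ we thus get from (\ref{rep}), Schwarz's inequality and (\ref{mom})
\[
\|1_{|q|>R}\Phi_t(s)\psi\|^2\le(2+\si t)^C\big(1_{|q|>R}\psi_s,\,e^{-2\phi(b_s)}\psi_s\big)\le Ce^{C\Lambda(\si t)-c_1\sqrt R}.
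\]
Since $\Lambda(\si t)\le CR^{2/5}$, this proves the claim.

If $t>T$, we use the claim for $\Phi_T(s)$. By Lemma \ref{lrough},
\[
\|\Phi_t(s)-\Phi_T(s)\|\le Ce^{C\Lambda(R^2)}\,\ell\big(e^{R^{1/5}}\big)\le C\exp(-\tfrac12R^{1/5}).
\]
\end{pf}

\section{Energies below the ionization threshold}

In this and the next section $\kappa=1$ and $\Pi'=\Pi$.

\begin{theorem}\label{tfac}
Let $I\subset(-\infty,\Sigma)$ be a compact interval and let $\chi$ be smooth and supported in $I$. Then the following holds for all $0<\si\le1/4$, with constants independent of $\si$ and $t$.
\begin{enumerate}
\item For all $t\in\R$,
\[
\big\|\Pi\chi(H)e^{-itH}\Pi-Z(t)\,\Pi\chi(\Ht)e^{-it\Ht}\Pi\big\|\le C\si\,|Z(t)| .
\]
\item There are bounded operators $J_\pm$, depending on $\si$ and $I$ but not on $\chi$, such that $\|1_I(\Ht)(J_\pm-\Pi)\|\le C\si$ and, for all $\eps>0$ and $t\ge0$,
\[
\big\|\Pi\chi(H)e^{-itH}\Pi-Z(t)\,J_-^*\chi(\Ht)e^{-it\Ht}J_+\big\|\le C_\eps(1+\si t)^{-1+\eps}\,|Z(t)| .
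\]
\end{enumerate}
\end{theorem}

We choose $\chi_0$ equal to one on $I$ and supported below $\Sigma$, and put $Y_t(s)=e^{is\Ht}\Phi_t(s)$.

\begin{lemma}\label{ly}
The limits $J_\pm=\lim_{s\to\pm\infty}Y_{\pm\infty}(s)$ exist in norm. For $t\ge0$,
\begin{align}
\|Y_{\pm t}(\pm t/2)-\chi_0(\Ht)\Pi\|&\le C\si,\label{y1}\\
\|Y_{\pm t}(\pm t/2)-J_\pm\|&\le C_\eps(1+\si t)^{-1+\eps}.\label{y2}
\end{align}
\end{lemma}
\begin{pf}
We treat the upper sign. Griesemer \cite[Theorem 1]{Gri} proved for semibounded operators obeying the IMS localization formula in $q$, as $H$ does, that $e^{a|q|}1_{(-\infty,\lambda]}(H)$ is bounded whenever $\lambda+a^2/2<\Sigma$. Hence (\ref{hyp}) holds for all $s$ and all $R\ge1$, with fixed $C_1,c_1$.

Let $0\le s\le t/2$. We split $h(s)$ at the radius $R=\br s^{1/2}$, which is at most $\br s/2$ since $\br s\ge4$. Inside we use Lemma \ref{lker}(2), and outside Lemma \ref{ltail} together with $\|h(s)\|\le C$. We treat $h(t-s)$ likewise, with $R=\br{t-s}^{1/2}$. This gives
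\begin{equation}\label{hphi}
\|h(u)\Phi_t(s)\|\le C\br u^{-2}\big(\|\Phi_t(s)\|+1\big)\qquad\text{for }u=s\text{ and }u=t-s .
\end{equation}
We have $i\partial_sY_t(s)=e^{is\Ht}(h(s)+h(t-s))\Phi_t(s)$. By Gronwall's inequality $\|\Phi_t(s)\|\le C$, and therefore
\begin{equation}\label{cauchy}
\|Y_t(s)-Y_t(s')\|\le C/\br{s'},\qquad0\le s'\le s\le t/2 .
\end{equation}
Taking $t=\infty$ we see that $J_+$ exists. Taking $s'=0$ and using Lemma \ref{lrough} we find $\|Y_t(t/2)-X\|\le C\si$.

To obtain (\ref{y1}) we compare $X$ with $\chi_0(\Ht)\Pi$. We differentiate (\ref{mu}) at $\mu=0$, with $b=e^{is\om}\om g$. Here $\|\phi(b)\Pi\|=\|\om g\|\le C\si$ and $|(b_u,v_q)|\le C\si^2$, so that
\[
\|\phi(\om g)e^{-isH}\Pi\|\le C\si(1+|s|).
\]
The other two terms of $H-\Ht$ have norm $O(\si)$. Duhamel's formula gives $\|(e^{-irH}-e^{-ir\Ht})\Pi\|\le C\si(1+|r|)^2$. Integrating against $\hat\chi_0$ we arrive at (\ref{y1}).

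For (\ref{y2}) we may assume $\eps<1$. The difference $\Delta(s)=\Phi_t(s)-\Phi_\infty(s)$ satisfies
\[
i\partial_s\big(e^{is\Ht}\Delta(s)\big)=e^{is\Ht}\big(h(s)\Delta(s)+h(t-s)\Phi_t(s)\big).
\]
Let $R=\br s^{1/2}$. The norm of $1_{|q|>R}\Delta(s)$ is bounded both by Lemma \ref{ltail} and by Lemma \ref{lrough}. A geometric mean of the two bounds gives
\[
\|1_{|q|>R}\Delta(s)\|\le Ce^{-\eps R^{1/5}/4+C\Lambda(R^2)}\,\ell(\si t)^{1-\eps/2}\le C_\eps\br s^{-2}(1+\si t)^{-1+\eps}.
\]
Consequently
\[
\|h(s)\Delta(s)\|\le C_\eps\br s^{-2}\big(\|\Delta(s)\|+(1+\si t)^{-1+\eps}\big).
\]
Furthermore $\|\Delta(0)\|\le C\ell(\si t)$, and $\int_0^{t/2}\|h(t-s)\Phi_t(s)\|ds\le C/\br t$ by (\ref{hphi}). Gronwall's inequality yields $\|\Delta(t/2)\|\le C_\eps(1+\si t)^{-1+\eps}$. Together with (\ref{cauchy}) for $Y_\infty$ this proves (\ref{y2}).
\end{pf}

\noindent{\it Proof of Theorem \ref{tfac}:} By Theorem \ref{tid},
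\[
M(t):=X^*e^{-itH}X=Z(t)\,Y_{-t}(-t/2)^*\,e^{-it\Ht}\,Y_t(t/2).
\]
Since $\chi\chi_0^2=\chi$,
\begin{equation}\label{conv}
\Pi\chi(H)e^{-itH}\Pi=\int_\R\hat\chi(r)\,M(t+r)\,dr .
\end{equation}
The operators $M(t)/Z(t)$ are uniformly bounded. By (\ref{zratio}) and the rapid decay of $\hat\chi$, replacing $Z(t+r)$ by $Z(t)$ under the integral costs at most $C|Z(t)|/\br t$, and $1/\br t=\si/(1+\si|t|)$. Now (1) follows from (\ref{y1}).

For (2) we note that for $t\ge0$ and all $r$,
\[
\big\|M(t+r)/Z(t+r)-J_-^*e^{-i(t+r)\Ht}J_+\big\|\le C_\eps(1+|r|)(1+\si t)^{-1+\eps}.
\]
If $t+r\ge0$ this follows from (\ref{y2}). Otherwise $|r|>t$, and it suffices that the left hand side is bounded. We insert this estimate in (\ref{conv}). Finally, letting $t\to\infty$ in (\ref{y1}) gives the bound on $1_I(\Ht)(J_\pm-\Pi)$. \hfill$\Box$

\section{Sharpness of the exponent and singularities of the resolvent}

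Let $g$ and $g'$ belong to two values of $\si$. Then $g'-g\in\cal D$, and $W(g'-g)$ transforms the first of the corresponding operators $\Ht$ into the second. So the eigenvalues of $\Ht$ do not depend on $\si$. We write $P_\lambda=1_{\{\lambda\}}(\Ht)$. The next theorem shows that the eigenvalues below $\Sigma$ can be read off from $H$.

\begin{theorem}\label{tsharp}
Let $\lambda$ lie in the interior of a compact interval $I\subset(-\infty,\Sigma)$.
\begin{enumerate}
\item For every integer $n>\gamma$, in the strong sense,
\begin{equation}\label{edge}
\lim_{\eps\downarrow0}\eps^{n-\gamma}\,\Pi(H-\lambda-i\eps)^{-n}\Pi=z\,i^{\,n-\gamma}\,\frac{\Gamma(n-\gamma)}{\Gamma(n)}\;J_-^*P_\lambda J_+ .
\end{equation}
\item Suppose that $\lambda$ is an eigenvalue of $\Ht$. Let $\chi$ be as in Theorem \ref{tfac}, with $0\le\chi\le1$ and $\chi(\lambda)=1$. Then for all small $\si$ the limit (\ref{edge}) is not zero, and there is a unit vector $\psi\in\Ran\Pi$ with
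\[
\tfrac13|Z(t)|\le\big|(\psi,\chi(H)e^{-itH}\psi)\big|\le2|Z(t)|\qquad\text{for all }t\in\R .
\]
\end{enumerate}
\end{theorem}
\begin{pf}
(1) Take $\chi=1$ near $\lambda$. The operator $(1-\chi(H))(H-\lambda-i\eps)^{-n}$ stays bounded as $\eps\downarrow0$. For the rest we use
\[
\chi(H)(H-\lambda-i\eps)^{-n}=\frac{i^n}{\Gamma(n)}\int_0^\infty t^{n-1}e^{-\eps t+i\lambda t}\chi(H)e^{-itH}dt .
\]
By Theorem \ref{tfac}(2) and Lemma \ref{lker}(4),
\[
\Pi\chi(H)e^{-itH}\Pi=z(it)^{-\gamma}J_-^*\chi(\Ht)e^{-it\Ht}J_++o(t^{-\gamma}).
\]
The remainder contributes $o(\eps^{\gamma-n})$. The main term contributes
\[
z\,i^{\,n-\gamma}\frac{\Gamma(n-\gamma)}{\Gamma(n)}\,J_-^*\chi(\Ht)\big(\eps+i(\Ht-\lambda)\big)^{\gamma-n}J_+ ,
\]
and (\ref{edge}) follows by the spectral theorem.

(2) Let $\Psi'$ be a normalized eigenvector for the parameter value $1/4$, and let $g'$ be the corresponding shift. For the value $\si$ we have the eigenvector $\Psi=W(f)\Psi'$, where $f=g-g'$. If $\si\le\tau/4$, the restriction $f_<$ of $f$ to $|k|<\si$ is supported in $|k|\ge\tau\si$ and is bounded by $|v_0|/\om$. Thus, as $\si\to0$,
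\[
\|f_<\|^2\le\gamma\log(1/\tau)+o(1)=\log(4/3)+o(1).
\]
Since $\Pi\Psi'\to\Psi'$,
\[
\|\Pi\Psi\|^2=\|\Pi W(f)\Pi\Psi'\|^2+o(1)=e^{-\|f_<\|^2}+o(1)\ge\tfrac34-o(1).
\]
It follows that $J_-^*P_\lambda J_+=\Pi P_\lambda\Pi+O(\si)$ is not zero for small $\si$. The vector $\psi=\Pi\Psi/\|\Pi\Psi\|$ satisfies $|(\Psi,\psi)|^2\ge\frac34-o(1)$. Hence $|(\psi,\chi(\Ht)e^{-it\Ht}\psi)|$ lies between $\frac12-o(1)$ and $1$ for all $t$. Theorem \ref{tfac}(1) completes the proof.
\end{pf}

\begin{corr}\label{cconf}
Let $V(q)\ge c|q|^\alpha-C$ with $\alpha>0$. Then for every $e\ne0$ Theorem \ref{tfac} holds for all $\chi\in C_0^\infty(\R)$, and Theorem \ref{tsharp}(2) applies to $\lambda=\inf\Spec\Ht$. In particular, the exponent $\gamma$ cannot be improved.
\end{corr}
\begin{pf}
We have $\Sigma=\infty$, since $H\ge V-C$. It remains to recall why $\Ht$ has a ground state, compare \cite{Ar}. Let $K\ge1$ have compact resolvent. By G\'erard's theorem \cite{Ger}, the operator $K+\Hf+\phi(u)$ has a ground state provided
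\[
\int(1+|k|^{-1})\|u(k)\|^2dk<\infty,\qquad\int|k|^{-2}\|u(k)K^{-1/2}\|^2dk<\infty .
\]
For $\Ht$ we take $K=\Hp-2D(0,q)+{\rm const}$ and $u=v_q-\vartheta v_0$. Then $|u|\le2|v_0|$. For $|k|\le\tau\si$ we also have $|u(k)|\le C|k|^{\delta-1/2}|q|^\delta$ with $\delta=\min\{1,\alpha/2\}$, and $|q|^\delta K^{-1/2}$ is bounded. So both conditions hold.
\end{pf}

The corollary covers both classes of potentials in \cite{LMS}. For potentials vanishing at infinity, ground states of $\Ht$ are constructed under a binding condition in \cite{Sas,Pan}.

\section{Decay at arbitrary energies}

Above $\Sigma$ the particle need not stay localized, and (\ref{hphi}) is no longer available. We use the sign of $\Im h$ instead. Let $\Pi'=\Pi\,1_{|q|\le R_0}$ with some $R_0>0$, and recall the function $\eta$ from (\ref{eta}).

\begin{theorem}\label{tuni}
Let $w>0$ and $\chi\in C_0^\infty((-\infty,w^2/2))$. Then for all $t\in\R$,
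\begin{equation}\label{uni}
\big\|\Pi'\,\chi(H-E_0)\,e^{-itH}\,\Pi'\big\|\le C\,(1+|t|)^{-\eta(w)^2\gamma}.
\end{equation}
The constant depends on $\rh,\chi,w,\si,R_0$, but not on $V$. For $w\le w_*$ the exponent equals $\gamma$.
\end{theorem}

In this section constants may depend on all the listed parameters. We choose a Gevrey function $\chi_0$ equal to one on the support of $\chi$ and vanishing beyond $a^2/2$, for some $0<a<w$. We apply Section 3 with $X=\chi_0(H-E_0)\Pi'$. The translation by $E_0$ does not change $|\hat\chi_0|$.

\begin{lemma}\label{lvel}
There is $s_1$, independent of $V$, such that for $|s|\ge s_1$,
\[
\|1_{|q|>w|s|}\,e^{-isH}X\|\le Ce^{-c\sqrt{|s|}} .
\]
\end{lemma}
\begin{pf}
Let $A=\sqrt{2(H-E_0)}$. For bounded, real Lipschitz functions $G(q)$ the IMS formula gives $\Re(e^G\psi,A^2e^{-G}\psi)\ge-\|\nabla G\|_\infty^2\|\psi\|^2$ in the sense of forms. Hence $\|e^Ge^{-uA^2}e^{-G}\|\le\exp(u\|\nabla G\|_\infty^2)$ for $u>0$. If $\psi,\psi'$ are supported in sets of positions at distance $L$, optimizing over $G$ gives
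\[
|(\psi,e^{-uA^2}\psi')|\le e^{-L^2/4u}\|\psi\|\,\|\psi'\|,\qquad u>0 .
\]
By \cite[Section 3]{CS} this Davies--Gaffney estimate implies that $(\psi,\cos(rA)\psi')=0$ for $|r|<L$. The proof there involves only the scalar function $(\psi,e^{-uA^2}\psi')$, so it applies to functions with values in Fock space.

The function $f(x)=e^{-isx^2/2}\chi_0(x^2/2)$ is even and supported in $[-a,a]$. Thus $f(A)=\int\hat f(r)\cos(rA)\,dr$, and the norm in the lemma is at most
\[
\int_{|r|\ge w|s|-R_0}|\hat f(r)|\,dr .
\]
Fix $w'\in(a,w)$. For large $|s|$ we have $|r|\ge w'|s|$ on the domain of integration. In
\[
\hat f(r)=\frac1{2\pi}\int e^{ir(x-sx^2/2r)}\chi_0(x^2/2)\,dx
\]
we substitute $x'=x-sx^2/2r$. On $[-a,a]$ this map has derivative at least $1-a/w'$. It is therefore an analytic change of variables, uniformly in $|s/r|\le1/w'$. Such changes preserve Gevrey bounds \cite{Rod}. As in (\ref{gev}) we get $|\hat f(r)|\le Ce^{-c\sqrt{|r|}}$, and the claim follows.
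\end{pf}

\noindent{\it Proof of Theorem \ref{tuni}:} Put $\eta=\eta(w)$ and choose $\kappa=\eta$. Let $s_2\ge\max\{s_0,s_1,1\}$ be so large that $ws\ge\br s^{1/2}$ for $s\ge s_2$. By Lemmas \ref{lvel} and \ref{ltail},
\[
\|1_{|q|>ws}\Phi_t(s)\|^2\le C\exp\big(-(ws)^{1/5}\big),\qquad s_2\le s\le t/2 .
\]
On $|q|\le ws$, Lemma \ref{lker}(3) applies to both $h(s)$ and $h(t-s)$. For a unit vector $\psi$, the function $n(s)=\|\Phi_t(s)\psi\|^2$ thus obeys
\begin{align*}
n'(s)&=2\big(\Phi_t(s)\psi,\ \Im(h(s)+h(t-s))\,\Phi_t(s)\psi\big)\\
&\le2\Big(\kappa\gamma(1-\eta)\Big(\frac1s+\frac1{t-s}\Big)+\frac C{s^2}\Big)n(s)+C\exp\big(-(ws)^{1/5}\big).
\end{align*}
By Lemma \ref{lrough}, $n(s)\le C$ for $s\le s_2$. Gronwall's inequality gives
\[
\|\Phi_t(t/2)\|\le C(1+|t|)^{\kappa\gamma(1-\eta)},
\]
and the same holds for $t<0$. By Theorem \ref{tid} and Lemma \ref{lker}(4),
\[
\|X^*e^{-itH}X\|\le C(1+|t|)^{-\kappa(2-\kappa)\gamma+2\kappa(1-\eta)\gamma}=C(1+|t|)^{-\eta^2\gamma}.
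\]
We pass from $\chi_0^2$ to $\chi$ as in (\ref{conv}). None of the constants involves $V$. \hfill$\Box$

\medskip
We conclude with the consequence for the spectral measure, which contains the absence of ground states proved in \cite{LMS}.

\begin{corr}
Let $w>0$ and $0<\alpha<1$ with $\alpha\le\eta(w)^2\gamma$, and let $0\le E<w^2/2$. Then for all intervals $I\subset[E_0,E_0+E]$,
\[
\|\Pi'\,1_I(H)\,\Pi'\|\le C\,|I|^\alpha,
\]
with $C$ independent of $V$ and $I$. In particular, $H$ has no eigenvalues.
\end{corr}
\begin{pf}
Choose $\chi\ge0$ as in Theorem \ref{tuni}, with $\chi=1$ on $[0,E]$. Let $\lambda$ be the midpoint of $I$ and $\delta=|I|>0$. Then $1_I(x)\le2\chi(x-E_0)\exp(-(x-\lambda)^2/\delta^2)$. By Fourier transformation and (\ref{uni}),
\[
\|\Pi'1_I(H)\Pi'\|\le C\delta\int_\R e^{-\delta^2t^2/4}(1+|t|)^{-\alpha}dt\le C\delta^\alpha .
\]
Letting $\delta\to0$ we see that every eigenvector of $H$ is orthogonal to $\Ran\Pi'$. Since $\Pi'\to1$ strongly as $\si\to0$ and $R_0\to\infty$, there are none.
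\end{pf}

\begin{thebibliography}{99}
\bibitem{Ar} Arai, A.: Ground state of the massless Nelson model without infrared cutoff in a non-Fock representation, {\it Rev. Math. Phys.} {\bf 13}, 1075--1094 (2001)
\bibitem{BN} Bloch, F. and Nordsieck, A.: Note on the radiation field of the electron, {\it Phys. Rev.} {\bf 52}, 54--59 (1937)
\bibitem{BF} Bony, J.-F. and Faupin, J.: Resolvent smoothness and local decay at low energies for the standard model of non-relativistic QED, arXiv:1104.3082
\bibitem{CFFS} Chen, T., Faupin, J., Fr\"ohlich, J. and Sigal, I.M.: Local decay in non-relativistic QED, arXiv:0911.0828
\bibitem{CS} Coulhon, T. and Sikora, A.: Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem, {\it Proc. London Math. Soc.} {\bf 96}, 507--544 (2008)
\bibitem{Der} Derezi\'nski, J.: Van Hove Hamiltonians -- exactly solvable models of the infrared and ultraviolet problem, {\it Ann. H. Poincar\'e} {\bf 4}, 713--738 (2003)
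\bibitem{DG} Derezi\'nski, J. and G\'erard, C.: Scattering theory of infrared divergent Pauli--Fierz Hamiltonians, {\it Ann. H. Poincar\'e} {\bf 5}, 523--577 (2004)
\bibitem{DK} De Roeck, W. and Kupiainen, A.: Approach to ground state and time-independent photon bound for massless spin-boson models, arXiv:1109.5582
\bibitem{Fro} Fr\"ohlich, J.: On the infrared problem in a model of scalar electrons and massless scalar bosons, {\it Ann. Inst. H. Poincar\'e} {\bf 19}, 1--103 (1973)
\bibitem{GGM} Georgescu, V., G\'erard, C. and M{\o}ller, J.S.: Spectral theory of massless Pauli--Fierz models, {\it Commun. Math. Phys.} {\bf 249}, 29--78 (2004)
\bibitem{Ger} G\'erard, C.: On the existence of ground states for massless Pauli--Fierz Hamiltonians, {\it Ann. H. Poincar\'e} {\bf 1}, 443--459 (2000)
\bibitem{Gri} Griesemer, M.: Exponential decay and ionization thresholds in non-relativistic quantum electrodynamics, {\it J. Funct. Anal.} {\bf 210}, 321--340 (2004)
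\bibitem{Hir} Hirokawa, M.: Infrared catastrophe for Nelson's model, arXiv:math-ph/0211051
\bibitem{HM} Hiroshima, F. and Matte, O.: Ground states and associated path measures in the renormalized Nelson model, arXiv:1903.12024
\bibitem{LMS} L\H{o}rinczi, J., Minlos, R.A. and Spohn, H.: The infrared behaviour in Nelson's model of a quantum particle coupled to a massless scalar field, arXiv:math-ph/0011043
\bibitem{LMS2} L\H{o}rinczi, J., Minlos, R.A. and Spohn, H.: Infrared regular representation of the three dimensional massless Nelson model, arXiv:math-ph/0107004
\bibitem{MS} McBryan, O.A. and Spencer, T.: On the decay of correlations in SO$(n)$-symmetric ferromagnets, {\it Commun. Math. Phys.} {\bf 53}, 299--302 (1977)
\bibitem{ND} Nozi\`eres, P. and De Dominicis, C.T.: Singularities in the x-ray absorption and emission of metals III, {\it Phys. Rev.} {\bf 178}, 1097--1107 (1969)
\bibitem{Pan} Panati, A.: Existence and non existence of a ground state for the massless Nelson model under binding condition, arXiv:math-ph/0609065
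\bibitem{Rod} Rodino, L.: {\it Linear Partial Differential Operators in Gevrey Spaces}, World Scientific, 1993
\bibitem{Sas} Sasaki, I.: Ground state of the massless Nelson model in a non-Fock representation, {\it J. Math. Phys.} {\bf 46}, 102107 (2005)
\bibitem{YFS} Yennie, D.R., Frautschi, S.C. and Suura, H.: The infrared divergence phenomena and high-energy processes, {\it Ann. Phys.} {\bf 13}, 379--452 (1961)
\end{thebibliography}

\end{document}
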